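\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\LH}{LH}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[How few Lipschitz harmonic functions?]{How few Lipschitz harmonic functions can a vertex-transitive graph have?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the space of Lipschitz harmonic functions on an infinite, locally finite vertex-transitive graph is infinite-dimensional unless the graph fibres over $\Z$. We then construct a Cayley graph of superpolynomial growth on which this space has dimension two, the least possible. Thus the converse of Kleiner's theorem fails for Lipschitz harmonic functions.
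\end{abstract}

\maketitle

\section{Introduction}

Let $\LH(G)$ be the space of real Lipschitz harmonic functions on a graph $G$. Kleiner's proof of Gromov's theorem \cite{Kl,ST} uses two facts about an infinite Cayley graph: $\LH(G)$ contains a non-constant function, and it is finite-dimensional if $G$ has polynomial growth. Amir, Blachar, Gerasimova and Kozma \cite{ABGK} proved the first fact for all infinite, locally finite vertex-transitive graphs. Their bound $\dim\LH(G)\ge2$ is attained by two-ended graphs \cite{GW}. We first strengthen their theorem as follows.

\begin{thm}\label{t:fibre}
Let $G$ be an infinite, connected, locally finite vertex-transitive graph. Then $\dim\LH(G)=\infty$, or $G$ fibres over $\Z$ in the following sense. There are a finite index subgroup $A\le\Aut(G)$, an epimorphism $\chi\colon A\to\Z$ and a harmonic function $h$ with $h(gx)=h(x)+\chi(g)$ for all $g\in A$, such that $\{h>0\}$ and $\{h<0\}$ both span connected subgraphs.
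\end{thm}

The function $h$ is Lipschitz and non-constant. Connectedness of half-spaces is the condition of Bieri, Neumann and Strebel \cite{BNS}; for a group it says that $\ker\chi$ is finitely generated.

One would like to replace the second alternative by polynomial growth. Whether $\dim\LH<\infty$ forces a group to be virtually nilpotent was asked by Benjamini, Duminil-Copin, Kozma and Yadin \cite[\S4]{BDKY}. The analogous statement for harmonic functions of linear growth holds for solvable and for linear groups, by Meyerovitch and Yadin \cite{MY}, and for connected groups, by Perl and Yadin \cite{PY}. Tointon \cite{To} showed that the space of all harmonic functions is finite-dimensional only for virtually cyclic groups. Our main result answers the question in the negative.

\begin{thm}\label{t:main}
There are a finitely generated group $Q$ of superpolynomial growth, an epimorphism $\chi\colon Q\to\Z$ and a Cayley graph of $Q$ whose only Lipschitz harmonic functions are $\alpha+\beta\chi$, with $\alpha,\beta\in\R$.
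\end{thm}

So the bound of \cite{ABGK} cannot be improved even for Cayley graphs of superpolynomial growth. Meyerovitch and Yadin conjectured that $\dim\LH<\infty$ implies that the space of harmonic functions of linear growth is finite-dimensional \cite[\S2.3]{MY}, and that this in turn implies virtual nilpotency \cite[Conjecture 1.1]{MY}. By Theorem~\ref{t:main} at least one of these conjectures is false. We do not determine which.

\section{Proof of Theorem \ref{t:fibre}}

\begin{defn}
For a real function $f$ on a graph, put $\Delta f(v)=\sum_{w\sim v}(f(v)-f(w))$ and $\|\nabla f\|=\sup_{v\sim w}|f(v)-f(w)|$. The function is harmonic if $\Delta f=0$, and Lipschitz if $\|\nabla f\|<\infty$.
\end{defn}

For the standard facts on electrical networks and mass transport used below, see \cite{LP}. The first step of the proof follows \cite{Kl,MY}, and the use of currents follows \cite{GW}.

\begin{proof}[Proof of Theorem \ref{t:fibre}]
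Suppose that $\dim\LH(G)<\infty$. A non-amenable transitive graph has an infinite-dimensional space of bounded harmonic functions (\cite{CPL}, see \cite[\S2]{ABGK}). So $G$ is amenable, and $\Aut(G)$ is amenable and unimodular \cite{SW}. Let $\mu$ be the Haar measure giving mass $1$ to vertex stabilizers. For an open subgroup $H$, the quotient $H\backslash G$ is a network with symmetric conductances $|\{y'\in Hy:y'\sim x\}|/\mu(H_x)$, and those which are non-zero are at least $1$.

Fix a vertex $o$ and define $b\colon G\to(\LH(G)/\R)^*$ by $b(x)(u)=u(x)-u(o)$. Automorphisms preserve the Lipschitz norm, hence an inner product. So $b$ is equivariant for an action of $\Aut(G)$ by Euclidean isometries. Finitely many points $b(x)$ affinely span the space, so the action has open kernel, and its image is a finitely generated amenable linear group. The image is infinite, because by \cite{ABGK} some $u\in\LH(G)$ is non-constant and thus takes infinitely many values. By the Tits alternative it is virtually solvable, so it has a finite index subgroup mapping onto $\Z$.

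This gives $A$ and $\chi$, with $N=\ker\chi$ open. The vertex stabilizers in $A$ are compact, so they lie in $N$ and there is $h$ with $h(gx)=h(x)+\chi(g)$. By mass transport $\sum_{x\in A\backslash G}\Delta h(x)/\mu(A_x)=0$. After adding an $A$-invariant function we may therefore assume that $h$ is harmonic. Its set of values is discrete, so by the maximum principle it is unbounded on each component of $\{h>0\}$.

Suppose that there are two such components $C\ne C'$. Let $H$ be the stabilizer of $C$ in $N$, and let $v=h\mathbf 1_C$. Then $\Delta v\le0$. The support of $\Delta v$ and the outer boundary of $C$ lie in a finite subset $B$ of $H\backslash G$. Exhaust $H\backslash G$ by finite connected subnetworks. In the $k$-th one, inject current $-\Delta v(x)/\mu(H_x)$ at each $x\in B$, and remove all of it at a vertex outside $C$ that tends to infinity with $k$. No edge carries more than the total current, so the potentials $\psi_k$ are uniformly Lipschitz. By the maximum principle, $\psi_k\le\max_B\psi_k$ everywhere and $\psi_k\ge\min_B\psi_k$ on $C$. Normalize and let $\psi$ be a subsequential limit. Then $u=v+\psi\in\LH(G)$ is bounded above off $C$, and is not bounded above on $C$.

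Choose $g\in A$ and a vertex $x'$ with $\chi(g)=1$ and $g^kx'\in C'$ for all $k\ge0$. To find them, start with any $g$ with $\chi(g)=1$, form a ray from the translates of a path joining $o$ to $go$, and move this ray deep into $C'$ by an element of $A$. Since $u$ is an affine function of $b$, the sequence $(u(g^kx'))_{k\in\Z}$ is linear plus bounded. It is bounded above, and so it is bounded. Now let $k\to\infty$ in such a way that the linear part of the isometry $g^k$ tends to the identity. For every vertex $x$ we get
\[
u(x)-u(x')=\lim\big(u(g^{-k}x)-u(g^{-k}x')\big).
\]
As $g^{-k}x\notin C$ for large $k$, the right side is bounded above independently of $x$. This is a contradiction. The same argument applies to $-h$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

The group $Q$ is a limit of virtually solvable groups $Q_k$, each mapping onto $\Z$. We think of $\chi$ as time. The group $Q_k$ moves finitely many particles on a Schreier graph, and each Lipschitz harmonic function on it is a sum of one-particle functions (\S\ref{s:split}). The Schreier graph is built from shear flows, in which a small spatial gradient forces a large gradient in the time direction, much as in Taylor dispersion (\S\S\ref{s:amp}--\ref{s:step}). Consequently a $1$-Lipschitz harmonic function on $Q_k$ varies by at most $1/k$ along the generators of $\ker\chi$. Finitely many relations suffice to guarantee this, and we keep them in $Q_{k+1}$. Permutational wreath products were used to control the growth of harmonic functions in \cite{AK}.

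We begin with a standard argument of Choquet--Deny type.

\begin{lem}\label{l:CD}
Let $T$ be an automorphism of a connected graph of bounded degree, with bounded displacement $d(v,Tv)$. Then $h\circ T-h$ is constant for every Lipschitz harmonic $h$. The constant is $0$ if $T$ has finite order.
\end{lem}

\begin{proof}
The functions $f=h\circ T-h$ and $e=f\circ T-f$ are bounded and harmonic. Suppose that $e(v_n)\to\delta=\sup e>0$. Harnack's inequality for $\delta-e$ gives $e(T^iv_n)\to\delta$ for each $i$. Summing over $i<k$ gives $k\delta\le2\sup|f|$ for all $k$, which is absurd. By symmetry $e=0$. Hence $h(T^kv)=h(v)+kf(v)$, and $f$ is constant because $h$ is Lipschitz.
\end{proof}

\subsection{Frames}
All the groups $Q_k$ are quotients of
\[
F=\langle t,w_1,\dots,w_{24}\mid w_j^2=[t,w_jtw_j]=1\rangle .
\]
Put $S=\{t^{\pm1},w_1,\dots,w_{24}\}$, $\chi(t)=1$ and $\chi(w_j)=0$. Each $\langle t,w_j\rangle$ is a copy of $\Z\wr(\Z/2)$, so $\ker\chi$ is generated by the set $S_0$ of involutions $w_j$, $t^{-1}w_jt$. A right $F$-set is a graph with edges from $q$ to $qs$, $s\in S$, where loops and multiple edges are allowed. We write $\nabla_sf(q)=f(qs)-f(q)$.

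Let $D_1=\langle a,b\rangle$ and $D_2=\langle w,\zeta w\rangle$ be infinite dihedral groups, generated by the indicated involutions. Let $N=D_2\wr D_1$ be the restricted wreath product, and let $\Gamma=N\rtimes\langle t\rangle$, where $t$ commutes with $D_1$ and $\zeta$, and $t^{-1}wt=\zeta w$. Then $t':=wtw=t\zeta$ and $\langle t,t'\rangle\cong\Z^2$. We also write $\chi$ for the projection $\Gamma\to\Z$. The group $\Gamma$ is solvable and has the presentation
\[
\big\langle t,a,b,w\ \big|\ a^2,\,b^2,\,w^2,\,[t,a],\,[t,b],\,[t,wtw],\ [D_2,dD_2d^{-1}]\ (1\ne d\in D_1)\big\rangle,
\]
where $D_2$ stands for $\langle w,t^{-1}wt\rangle$. Since $N$ is generated by four involutions, $\Lambda=[N,N]$ has finite index in $N$.

\begin{defn}
Let $H$ be $F$ or $\Gamma$. An \emph{$H$-frame} is a transitive right $F$-set $\Omega$, together with a commuting free left action of $H$ with finitely many orbits, and a \emph{level} function $\tau\colon\Omega\to\Z$ satisfying $\tau(\gamma qg)=\chi(\gamma)+\tau(q)+\chi(g)$. We denote by $Q(\Omega)$ the image of $F$ in $\Sym(\Omega)$.
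\end{defn}

The word \emph{orbit} will refer to the left action. Choose representatives of the orbits at level $0$. For a representative $p$ and $g\in F$, write $pg=c(p,g)\,(p\cdot g)$, where $c(p,g)\in H$ and $p\cdot g$ is a representative. Then $\chi(c(p,g))=\chi(g)$. For $n\in H$, let $n_p$ be the $H$-equivariant permutation that sends $p$ to $np$ and fixes the other orbits pointwise. We have
\begin{equation}\label{e:conj}
g^{-1}n_pg=(\gamma^{-1}n\gamma)_{p\cdot g},\qquad\gamma=c(p,g).
\end{equation}
By transitivity, $\{n\in H:n_p\in Q(\Omega)\}$ is a normal subgroup of $H$ that does not depend on $p$. We call an $F$-frame \emph{rich} if this subgroup contains $[w_1,w_2]$.

In a $\Gamma$-frame, two or three points of level $0$ in distinct orbits determine an equivariant \emph{transposition} or \emph{$3$-cycle}. The $3$-cycles supported on a set $Y$ of at least five orbits generate
\[
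E_Y=\Big\{((n_y),\sigma)\in N\wr\Alt(Y):\prod_y n_y\in\Lambda\Big\},
\]
which has finite index in $N\wr\Sym(Y)$. Indeed, they generate all products of two transpositions. These include the elements $n_pn_{p'}^{-1}$, whose commutators give $\Lambda_p$. We call a $\Gamma$-frame \emph{rich} if its orbits can be partitioned into classes $Y$, each of size at least six, with $E_Y\le Q(\Omega)$.

The next proof uses the embedding trick of Neumann and Neumann \cite{NN}.

\begin{prop}\label{p:close}
Let $\Omega$ be a rich $\Gamma$-frame, and let $\mathcal R\subset F$ be a finite set acting trivially on $\Omega$. There is a rich $F$-frame on which $\mathcal R$ acts trivially, and whose set of orbits maps $F$-equivariantly onto that of $\Omega$.
\end{prop}

\begin{proof}
Define $\Gamma_R$ like $\Gamma$, keeping only those relations $[D_2,dD_2d^{-1}]$ with $|d|\le R$. Let $P$ be the set of representatives in $\Omega$, and fix $p\in P$. Choosing words for $c(p',t)$ and $c(p',w_j)$, $p'\in P$, gives an action of the free group on $t,w_1,\dots,w_{24}$ on $\Gamma_R\times P$. Consider the following finite list of words:
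\begin{itemize}
\item the relators of $F$, and words representing $\mathcal R$;
\item words that take $p$ to $tp$, $ap$, $bp$ and $wp$;
\item words that act as $[n,n']_p$, for $n,n'\in\{a,b,w,t^{-1}wt\}$.
\end{itemize}
Finitely many relations of $\Gamma$ imply that these words act as stated, so for large $R$ they act in the same way on $\Gamma_R\times P$. We obtain a transitive $F$-set on which $\mathcal R$ acts trivially. By \eqref{e:conj}, the image of $F$ contains $n_p$ for every $n$ in the derived subgroup of $\ker(\Gamma_R\to\Z)=\langle a,b,w,t^{-1}wt\rangle$.

Let $\bar D=D_1/\langle(ab)^{2^{26}R}\rangle$ and $d_j=(ab)^{2^jR}$ for $1\le j\le24$. Define a right action on $F\times\bar D$ as follows. The generator $t$ multiplies the first coordinate, $a$ and $b$ multiply the second, and $w$ sends $(g,d_j)$ to $(gw_j,d_j)$ and fixes all other points. Then $dD_2d^{-1}$ is supported over $\{d_jd^{-1}\}_j$, which is disjoint from $\{d_j\}_j$ when $1\le|d|\le R$. So this is an action of $\Gamma_R$, and it is transitive. The sets $\{d_jd_1^{-1}\}_j$ and $\{d_jd_2^{-1}\}_j$ meet only in $1$. Hence $[d_1wd_1^{-1},d_2wd_2^{-1}]$ acts as $[w_1,w_2]$ on $F\times\{1\}$ and trivially elsewhere. The required frame is $(F\times\bar D)\times P$, with $(z,p')g=(z\,c(p',g),p'\cdot g)$ and $c$ the lifted cocycle.
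\end{proof}

\subsection{Splitting into one-particle functions}\label{s:split}

\begin{prop}\label{p:split}
Let $\Omega$ be a rich $\Gamma$-frame with set of representatives $P$. Every Lipschitz harmonic function $u$ on $Q=Q(\Omega)$ has the form
\[
u(g)=c\chi(g)+\sum_{p\in P}h_p(pg),
\]
where $h_p\in\LH(\Omega)$ and $|\nabla_sh_p(q)|\le\osc_{n\in N}\nabla_sh_p(nq)$ for all $q\in\Omega$, $s\in S$.
\end{prop}

\begin{proof}
\emph{Step 1: mixed differences vanish.} Let $p\ne p'$ and $n,n'\in\Lambda$. Put $Uf(g)=f(n_pg)$ and $U'f(g)=f(n'_{p'}g)$. We claim that $v=(U-1)(U'-1)u$ is zero. Since $n_p$ and $n'_{p'}$ commute, for every $g$ the function $u_g(k,l)=U^kU'^lu(g)$ is Lipschitz on $\Z^2$.

Let $\pi\colon\Gamma\to D_1$ be the projection, and consider the normal subgroups
\[
\Lambda^0=1,\qquad\Lambda^1=\textstyle\bigoplus\langle\zeta^2\rangle,\qquad\Lambda^2=\Lambda\cap\bigoplus D_2,\qquad\Lambda^3=\Lambda
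\]
of $\Gamma$. For $n\in\Lambda^i$ and $\gamma\in\Gamma$, the coset $\gamma^{-1}n\gamma\Lambda^{i-1}$ contains an element of length at most $C_n(1+|\pi\gamma|)$ in $\Lambda$, and at most $C_n$ if $i=3$. Indeed, for $i\le2$ the conjugates of $n$ under $\ker\pi$ fall into finitely many classes modulo $\Lambda^{i-1}$, while $\Lambda^3/\Lambda^2\cong\Z$.

Take $n\in\Lambda^i$ and $n'\in\Lambda^j$, and use induction on $i+j$. By induction $(U'-1)u$ is invariant under $\Lambda^{i-1}_p$, and $(U-1)u$ is invariant under $\Lambda^{j-1}_{p'}$. So $v$ is invariant under both groups. If $i=3$, then by \eqref{e:conj} the element $n_p$ has bounded displacement on $\Lambda^2_p\backslash Q$. Lemma~\ref{l:CD} shows that $v$ is constant, and the constant is $0$ because $u_g$ is Lipschitz. The case $j=3$ is the same, so assume that $i,j\le2$.

We shall use the following fact twice. If a group acts on a connected graph with finitely many orbits, and $\epsilon$ is a non-trivial character with values $\pm1$, then $\Delta$ is bijective on the finite-dimensional space of $\epsilon$-equivariant functions. This follows from the maximum principle.

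Let $D_1$ act on $\R$ by $a(x)=-x$ and $b(x)=1-x$. By the fact, there is a harmonic $J\colon\Omega\to\R$ with $J(\gamma q)=\pi(\gamma)(J(q))$. Put $I(g)=J(pg)$ and $I'(g)=J(p'g)$. These functions are invariant under $U$ and $U'$. By \eqref{e:conj} and the length estimate above,
\begin{equation}\label{e:min}
|v|\le C\big(1+\min(|I|,|I'|)\big).
\end{equation}
The finite index subgroup of $Q$ that preserves every orbit acts on each of $I,I'$ by maps $x\mapsto\pm x+c$. The product of the two signs is a character, which is non-trivial by richness, and $\Delta(II')=-\sum_s\nabla_sI\,\nabla_sI'$ is equivariant for it. So there is a bounded $\beta$ such that $II'-\beta$ is harmonic. Put
\[
\Psi=(\kappa+|I|)(\kappa+|I'|)-\sgn(I)\sgn(I')\beta,\qquad
B=\{\min(|I|,|I'|)\le\|\nabla J\|\}.
\]
The function $\Psi$ is harmonic off $B$. For large $\kappa$ we have $\Psi\ge(1+|I|)(1+|I'|)$, and the ratio of its values at adjacent vertices tends to $1$ uniformly as $\kappa\to\infty$.

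Let $\theta$ be a smooth function on the torus $\{|z_1|=|z_2|=1\}$ whose support avoids the circles $z_1=1$ and $z_2=1$. There is $\alpha<1$ such that the Fourier coefficients of $(\frac{1+z_1}2)^k(\frac{1+z_2}2)^l\theta$ have $\ell^1$ norm $O(\alpha^{k+l})$. Let $\Phi$ be the pointwise supremum of $|f|$ over the harmonic functions
\[
f=\alpha^{-k-l}\,U^{k'}U'^{l'}\Big(\frac{1+U}2\Big)^k\Big(\frac{1+U'}2\Big)^l\theta(U,U')v,\qquad k,l\ge0,\quad k',l'\in\Z.
\]
Then $\Phi$ is subharmonic, satisfies \eqref{e:min}, and is invariant under $U$, $U'$, $\Lambda_p^{i-1}$ and $\Lambda_{p'}^{j-1}$.

Let $W$ be the transition operator of lazy random walk. There is $r$ such that, whenever $|I(g)|\le\|\nabla J\|$, some $g'\in\Lambda^{i-1}_pn_pg$ lies within distance $r$ of $g$. So $W^r(g,\cdot)\ge c_0(\delta_g+\delta_{g'})$ for a fixed $c_0>0$. For $f$ as above we have $f=W^rf$ and $|f(g)+f(g')|\le2\alpha\Phi(g)$. Hence
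\[
\Phi(g)\le W^r\Phi(g)-2c_0(1-\alpha)\Phi(g).
\]
The same holds with $I'$ in place of $I$, so $(1+c_1)\Phi\le W^r\Phi$ on $B$ for some $c_1>0$.

Fix $\kappa$ so large that $W^r\Psi\le(1+c_1/2)\Psi$, and suppose that $\sigma=\sup\Phi/\Psi$ is positive. Put $\sigma'=\sigma(1+c_1/2)/(1+c_1)$. The function $\Phi-\sigma'\Psi$ is subharmonic off $B$ and non-positive on $B$. By \eqref{e:min} it is also non-positive where $|I|+|I'|$ is large, and it is bounded above. Random walk almost surely leaves any set on which $I$ is bounded. So optional stopping gives $\Phi\le\sigma'\Psi$ everywhere, a contradiction.

Thus $\theta(U,U')v=0$ for all such $\theta$. The Fourier transform of the bounded function $(k,l)\mapsto U^kU'^lv(g)$ is therefore supported on the two circles. It is a distribution of finite order, so $(U-1)^m(U'-1)^mu=0$ for some $m\ge1$. A bounded polynomial sequence is constant. Applying this to the differences of $u_g$, first in one variable and then in the other, gives $v=0$.

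\smallskip
\emph{Step 2: the decomposition.} Let $Q_p$ be the stabilizer of the point $p$, so that $\Omega=Q_p\backslash Q$. It commutes with $\Lambda_p$, and it contains $H=\prod_{p'\ne p}\Lambda_{p'}$ as a normal subgroup of finite index. So it is amenable. It also has a finite index subgroup generated by $3$-cycles, so it has no non-zero homomorphism to $\R$. By \eqref{e:conj}, its elements act on $H\backslash Q$ with bounded displacement. Step 1 and Lemma~\ref{l:CD} now show that $g\mapsto u(n_pg)-u(g)$ is $Q_p$-invariant for every $n\in\Lambda$.

Let $u_p(g)$ be the mean of $k\mapsto u(kg)-u(k)$ for a right-invariant mean on $Q_p$. This is a Lipschitz harmonic function. The difference $u_p(kg)-u_p(g)$ does not depend on $g$ and is a homomorphism in $k\in Q_p$, so it is zero. Hence $u_p(g)=h_p(pg)$ with $h_p\in\LH(\Omega)$. Moreover $u_p(n_pg)-u_p(g)=u(n_pg)-u(g)$ for $n\in\Lambda$. So $u-\sum_pu_p$ is invariant under $\prod_p\Lambda_p$, which has finite index in $\ker\chi$. By Lemma~\ref{l:CD} it is invariant under $\ker\chi$. Being harmonic, it is an affine function of $\chi$.

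Finally, average $h_p$ in the same way over the left action of $N$, which is amenable and generated by involutions. The result is a Lipschitz harmonic function on $N\backslash\Omega$. By Lemma~\ref{l:CD} for $t$ and the maximum principle, it equals $c_p\tau$ plus a constant. Replace $h_p$ by $h_p-c_p\tau$. Then $n\mapsto\nabla_sh_p(nq)$ has mean zero, which gives the last assertion.
\end{proof}

\subsection{Amplifiers}\label{s:amp}
Until the end of \S\ref{s:step} we fix a rich $F$-frame $\Omega_0$, with set of representatives $X$ and cocycle $c$. Constants $C$ and $O(\cdot)$ depend only on $\Omega_0$, unless a subscript shows otherwise. The \emph{thickening} of a right $F$-set $Z$ is
\[
\widehat Z=X\times Z,\qquad(x,q)g=(x\cdot g,\;q\,c(x,g)).
\]
Thus $\widehat F=\Omega_0$, and an element that acts trivially on $\Omega_0$ acts trivially on $\widehat Z$. Since $\Omega_0$ is transitive,
\begin{equation}\label{e:qi}
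\text{for all $x,x'\in X$, $\gamma\in F$ there is $g\in F$ with $(x,q)g=(x',q\gamma)$ for all $Z$ and $q$.}
\end{equation}
In particular $\widehat Z\to Z$ is a quasi-isometry with uniform constants. For a function $h$ on $\widehat Z$ and $q\in Z$, define the spatial gradient
\[
\nu_h(q)=\max\{|h(x,q)-h(x',qn)|:x,x'\in X,\ n\in S_0\cup\{1\}\}.
\]
Define the full gradient $\lambda_h(q)$ in the same way, allowing $n=t^{\pm1}$ as well.

For $1\le d\le4$ and $M\ge0$, the \emph{amplifier} $\mathsf A(d,M)$ is the set of triples $(\tau,z,y)$ with $\tau\in\Z$, $z\in\Z^d$ and $y\in\{\pm je_i:0\le j\le M,\ 1\le i\le d\}$. We call $y$ the \emph{lane}. The lanes span a subtree of $\Z^d$. Put
\[
(\tau,z,y)t=(\tau+1,z+2y,y).
\]
For each $i$, two of the $w_j$ act on $z_i$ by the two perfect matchings of $\Z$ into consecutive pairs. Another $2d$ of them act on $y$ by the colour classes of a proper edge colouring of the tree of lanes. The remaining $w_j$ act trivially. Those of the first kind commute with $t$. For those of the second kind, $w_jtw_j$ is a translation in each lane, so it commutes with $t$. Hence $\mathsf A(d,M)$ is an $F$-set.

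Translations of $(\tau,z)$ by $\Z\times(2\Z)^d$ are automorphisms of bounded displacement. We call functions invariant under them \emph{periodic}. The translates of the fundamental domain $\{\tau=0,\ z\in\{0,1\}^d\}$ are called \emph{cells}.

\begin{lem}\label{l:amp}
Up to constants, the Lipschitz harmonic functions on $\widehat{\mathsf A}(d,M)$ are
\[
h=c\tau+\langle\xi,z\rangle+\varphi_\xi,\qquad c\in\R,\ \xi\in\R^d,
\]
where $\varphi_\xi$ is periodic and $\|\nabla\varphi_\xi\|\le C\sqrt{M+1}\,|\xi|$. If $M$ is large enough, then $\nu_h\le C\sqrt M|\xi|$ everywhere, and the average of $\lambda_h$ over a cell is at least $M|\xi|/C$.
\end{lem}

\begin{proof}
Let $|\xi|=1$, $f=\langle\xi,z\rangle$ and $A(q)=f(qt)-f(q)=2\langle\xi,y\rangle$. We regard these also as functions on the thickening. We have $A(qt)=A(q)$, and both $B_j(q)=A(qw_j)-A(q)$ and $f(qw_j)-f(q)$ are bounded by $2$. So $f(q\gamma)-f(q)=\chi(\gamma)A(q)+O_\gamma(1)$. Hence $\nu_f\le C$ and $\nabla_sf=\chi(s)A+O(1)$ on the thickening.

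Let $\varphi$ be periodic. Taking sums and norms over one period, we get
\[
\sum_{v,s}\nabla_sf(v)\nabla_s\varphi(v)=2\sum_v\varphi(v)\big(A(vt^{-1})-A(v)\big)+O(\|\nabla\varphi\|_1).
\]
For $v=(x,q)$ with $x$ fixed, $A(vt^{-1})-A(v)$ is a sum of boundedly many terms $B_j(q\gamma)$ with $|\gamma|\le C$. Since $B_j(qw_j)=-B_j(q)$,
\[
\sum_q\varphi(x,q)B_j(q\gamma)=\frac12\sum_qB_j(q)\big(\varphi(x,q\gamma^{-1})-\varphi(x,qw_j\gamma^{-1})\big),
\]
and this is $O(\|\nabla\varphi\|_1)$ by \eqref{e:qi}. Therefore $|\sum\nabla f\,\nabla\varphi|\le C\|\nabla\varphi\|_1$.

Let $\varphi_\xi$ minimize the energy of $f+\varphi$ per period, so that $f+\varphi_\xi$ is harmonic. A period has $O(M+1)$ vertices, so
\[
\|\nabla\varphi_\xi\|_2^2\le C\|\nabla\varphi_\xi\|_1\le C\sqrt{M+1}\,\|\nabla\varphi_\xi\|_2 .
\]
This gives the bounds on $\varphi_\xi$ and $\nu_h$. The function $\tau$ is harmonic. By Lemma~\ref{l:CD} and the maximum principle there are no further Lipschitz harmonic functions. Finally $\lambda_h\ge|c+2\langle\xi,y\rangle|-C\sqrt M|\xi|$, and the set of lanes is symmetric.
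\end{proof}

\subsection{Junctions}\label{s:junction}
Let $M,K,\rho$ be large integers, with $K$ and $\rho$ even. A \emph{block} is a copy of $\mathsf A(4,K/2)$ and a \emph{wire} is a copy of $\mathsf A(1,M)$. A \emph{line} is an orbit of the right action of $\langle t\rangle$; it has one point on each level.

To join two lines by a \emph{strip} of length $m$, insert $m-1$ new lines between them and match consecutive lines level by level, using two generators $w_j$ alternately. To attach \emph{pendants} to a line, add two new lines and match them with it level by level, one by $w_1$ and the other by $w_2$. Such matchings commute with $t$. We use disjoint sets of generators for pendants, blocks, wires and strips, $2+16+4+2=24$ in all. A generator acts trivially wherever it has not been defined. A two-sided infinite strip is a copy of $\mathsf A(1,0)$.

Let $\mathsf P$ be a wire with pendants attached to the line $z=y=0$. The \emph{junction} $\mathsf J$ consists of one block, wires indexed by $j\in\Z$, and strips. Fix a lane $y_0\in\{0,\frac K2e_1\}$ of the block. For $k\in\Z$, the line through $(0,ke_1,y_0)$ is called \emph{port} $k$. For each $j$ and each $0\le k<K$, join port $jK+k$ to the line $z=k\rho$, $y=0$ of wire $j$ by a strip of length $\rho^2$.

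The \emph{core} is the union of the strips or pendants. For a function $h$ on $\widehat{\mathsf J}$ or $\widehat{\mathsf P}$, let $\ell(h)$ be the limit superior of $\lambda_h(q)$ as $q$ stays on level $0$ and its distance from the core tends to infinity.

\begin{prop}\label{p:junction}
Let $\eps>0$. If $M$ is large, $K$ is large given $M$, and $\rho$ is large given both, then every Lipschitz harmonic function on $\widehat{\mathsf J}$ or $\widehat{\mathsf P}$ satisfies $\sup\nu_h\le\eps\,\ell(h)$.
\end{prop}

\begin{proof}
Let $T$ translate $(\tau,z)$ by $(1,2y_0)$ in the block, and increase $\tau$ by $1$ elsewhere. This is an automorphism of bounded displacement, so $h\circ T-h$ is a constant $c$. Lane $0$ of a wire shows that $|c|\le\ell(h)$. Subtracting $c\tau$ leaves $\nu_h$ unchanged and at most doubles $\ell(h)$. So we assume that $h$ is $T$-invariant, and from now on all graphs are thickened and taken modulo $T$. Write $h_\xi$ for the $T$-invariant function of Lemma~\ref{l:amp} with parameter $\xi$, on a block, a wire or a strip.

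Wires and strips are now periodic tubes with finite cross-sections. A function $h$ that is harmonic on a stretch of a tube has the same flux through all its cross-sections. The flux of $h_1$ is non-zero, by Green's formula on a period. We call the ratio of the fluxes of $h$ and $h_1$ the \emph{slope} of $h$. The sum of $h(v)h_1(v')-h(v')h_1(v)$ over the edges of a cross-section is also constant. It follows that the increment of $h$ between positions $z$ and $z'$ is
\begin{equation}\label{e:drop}
\text{slope}\cdot(z'-z)+O_M(\|\nabla h\|).
\end{equation}
In particular, consider a connected graph that consists of finitely many half-infinite tubes and a finite part. A Lipschitz harmonic function on it with zero slopes is bounded, and hence constant by recurrence.

On an end of a wire, the limits of translates of $h$ are the functions $h_\xi$ plus constants, where $\xi$ is the slope of $h$ on that end. So Lemma~\ref{l:amp} gives
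\begin{equation}\label{e:end}
M|\xi|\le C\ell(h).
\end{equation}

\emph{Step 1: a wire with one attachment.} Attach pendants, or one half-infinite strip, to the line $z=y=0$ of a wire. Let $h$ be Lipschitz and harmonic, with slope $\xi$ on the left end and slope $f$ on the strip ($f=0$ for pendants). We claim that
\begin{equation}\label{e:wire}
\nu_h\le C\sqrt M|\xi|+C_M|f|,\qquad\lambda_h\le C_M(|\xi|+|f|).
\end{equation}
Extend $h_\xi$ to the attachment by its value at a vertex over $z=y=0$. Within distance $C$ of that vertex the gradient is $O(\sqrt M|\xi|)$, since $|y|\le C$ there. The Laplacian of the extension is supported on this bounded set, has size $O(\sqrt M|\xi|)$, and has sum zero by conservation of flux. By Thomson's principle we can make the extension harmonic by adding a function of energy $O(M\xi^2)$, which necessarily has zero slopes. This treats $f=0$. The same patching gives a harmonic function with $\xi=0$, $f=1$ and gradient at most $C_M$. Since the slopes determine $h$ up to a constant, \eqref{e:wire} follows. Together with \eqref{e:end} it proves the proposition for $\mathsf P$.

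\smallskip
\emph{Step 2: the block.} Let $h$ be harmonic on the junction, with $\|\nabla h\|=1$. Restrict it to the block and compute its Laplacian as a function on the block alone. The result is bounded by $C$ and is supported within distance $C$ of the ports. Modulo translation by $2e_1$, this neighbourhood is a finite subset of a $\Z^3$-periodic graph, whose Green function vanishes at infinity. We subtract the Green potential and apply Lemma~\ref{l:amp}. After adding a constant to $h$ we obtain, on the block,
\begin{equation}\label{e:block}
|h-h_\xi|\le\vartheta_K(\text{distance to the ports})
\end{equation}
for some $\xi\in\R^4$. Here $\vartheta_K$ is bounded, tends to $0$, and does not depend on $h$ or $\rho$. In particular $K|\xi|\le C\ell(h)$.

Next, consider a block with a half-infinite strip at every port. Let $h$ be a Lipschitz harmonic function on it that satisfies \eqref{e:block}, and whose slopes on the strips are at most $f_*$ in absolute value. We claim that
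\begin{equation}\label{e:ports}
\nu_h\le C(\sqrt K|\xi|+f_*),\qquad\lambda_h\le C(K|\xi|+f_*).
\end{equation}
Extend $h_\xi$ to a function $\tilde h$ as follows. On each strip use the function of Lemma~\ref{l:amp} that has the same slope as $h$, with the additive constant chosen to match a value of $h_\xi$ over the port. Then $\tilde h$ satisfies \eqref{e:ports}. Its Laplacian is supported within distance $C$ of the ports, and has size $O(\sqrt K|\xi|+f_*)$ because $|y-y_0|\le C$ there. By \eqref{e:drop} and \eqref{e:block}, $h-\tilde h$ is bounded, and it tends to $0$ in the block away from the ports.

Project random walk to the quotient by $2e_1$. There the $C$-neighbourhood of the ports has boundedly many vertices. Each of them has effective resistance at most $C$ to infinity, because the coordinates $z_2,z_3,z_4$ of lane $y_0$ give a rough embedding of $\Z^3$ with constants independent of $K$. So the expected time spent in that neighbourhood is at most $C$. Since the strips are recurrent, the walk almost surely reaches points of the block arbitrarily far from the ports. Optional stopping gives $|h-\tilde h|\le C(\sqrt K|\xi|+f_*)$, and \eqref{e:ports} follows.

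\smallskip
\emph{Step 3: the strips share the flux.} Return to the junction, with $\|\nabla h\|=1$. We fix $M$ and $K$ and let $\rho\to\infty$; the terms $o(1)$ are uniform in $h$. The $K$ strips of a given wire start within distance $O(K\rho)$ of each other, and likewise end. They have length $\rho^2$, so by \eqref{e:drop} their slopes differ by $o(1)$.

Let $\xi_0,\dots,\xi_K$ be the slopes on the stretches into which these strips cut the wire. By conservation of flux, $\xi_{k+1}-\xi_k$ is the slope on the $k$-th strip times a non-zero constant that depends only on $M$ and $\Omega_0$. Applying \eqref{e:end} to $\xi_0$ and $\xi_K$, we obtain
\begin{equation}\label{e:share}
|\xi_k|\le C\ell(h)/M+o(1),\qquad|\text{slope on any strip}|\le C_M\ell(h)/K+o(1).
\end{equation}

\emph{Step 4: conclusion.} Take $\rho\to\infty$, harmonic functions $h^{\rho}$ with $\|\nabla h^{\rho}\|=1$, and base points $q_\rho$. Along a subsequence $\ell(h^{\rho})\to\ell$, and the pointed graphs and the normalized functions converge. The limit graph is a block, a wire, a strip, or one of the graphs in \eqref{e:wire} and \eqref{e:ports}. The estimates \eqref{e:block} and \eqref{e:share} pass to the limit. Hence
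\[
\lim\nu_{h^\rho}(q_\rho)\le\big(CM^{-1/2}+CK^{-1/2}+C_M/K\big)\ell,\qquad
\lim\lambda_{h^\rho}(q_\rho)\le C_M\ell .
\]
If $q_\rho$ nearly maximizes $\lambda_{h^\rho}$, the second inequality shows that $\ell(h^\rho)$ stays bounded away from $0$. If $q_\rho$ nearly maximizes $\nu_{h^\rho}$, the first then gives the proposition.
\end{proof}

\subsection{The inductive step}\label{s:step}

\begin{prop}\label{p:step}
For every $\eps>0$ there is a $\Gamma$-frame $Z$ such that $\widehat Z$ is a rich $\Gamma$-frame, and every harmonic function $u$ on $Q(\widehat Z)$ with $\|\nabla u\|\le1$ satisfies
\[
|u(n)-u(1)|\le C\eps\qquad\text{for all }n\in S_0 .
\]
Moreover the $w_j$ act on $\Gamma\backslash Z$ as distinct non-trivial permutations.
\end{prop}

\begin{proof}
\emph{Construction.} Choose $M,K,\rho$ as in Proposition~\ref{p:junction}, and so large that Lemma~\ref{l:amp} gives $\nu_h(q)\le\eps\avg_{\mathrm{cell}(q)}\lambda_h$ on blocks and on wires. Let $L$ be an even integer, much larger than these, to be chosen last.

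Let $\mathsf B$ be a block with $z_2,z_3,z_4$ reduced modulo $6L$. The group $\langle t,t'\rangle\le\Gamma$ acts freely on it from the left, with $t$ and $t'$ translating $(\tau,z)$ by $(1,0)$ and $(1,Ke_1)$. Let $\mathsf W_a,\mathsf W_b,\mathsf W_w$ be wires with $z$ reduced modulo $4L$, on which $t$ acts from the left by increasing $\tau$. We start from the disjoint union of the induced sets $\Gamma\times_{\langle t,t'\rangle}\mathsf B$ and $\Gamma\times_{\langle t\rangle}\mathsf W_\gamma$, $\gamma\in\{a,b,w\}$. For $1\le i\le6$ and $0\le k<K$, put
\[
p_{i,k}=(0,\;ke_1+iLe_2,\;y_i)\in\mathsf B,\qquad y_1=\dots=y_5=0,\quad y_6=\tfrac K2e_1 .
\]
For each $(\gamma,i)\in\{(a,1),(b,3),(w,5)\}$ and each $k$, add two strips of length $\rho^2$. One joins the lines through $(0,k\rho,0)\in\mathsf W_\gamma$ and $p_{i,k}$. The other joins the lines through $(0,2L+k\rho,0)\in\mathsf W_\gamma$ and $\gamma p_{i+1,k}$. Attach pendants to the line through $(0,L,0)\in\mathsf W_a$. Finally add all $\Gamma$-translates of these strips and pendants, and call the result $Z$.

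This is consistent, because the points just named lie in distinct orbits and all satisfy $qt=tq$. For $wp_{6,k}$ this holds since $p_{6,k}t=t'p_{6,k}$ and $wt'=tw$. The assertion about $\Gamma\backslash Z$ is clear from the construction. The \emph{core} of $Z$ is again the union of the strips and pendants. As $L\to\infty$, the set $Z$, pointed at bounded distance from the core, converges along subsequences to $\mathsf J$ or $\mathsf P$.

\smallskip
\emph{Richness.} Remove the pendants from level $0$, and use only the edges of $w_3,\dots,w_{24}$. The component containing level $0$ of $\mathsf B$ meets every remaining orbit. Its stabilizer contains $\zeta=t^{-1}t'$, and it contains $a,b,w$ because of the wires. So the stabilizer is $N$, and this graph is connected. Hence $Z$ and $\widehat Z$ are $\Gamma$-frames.

The generators $w_1,w_2$ act as transpositions with one common point, and $w_3,\dots,w_{24}$ fix the pendants. By conjugating we see that $Q(Z)$ contains the transposition of a pendant point with any non-pendant point of level $0$, and therefore all transpositions. So all $3$-cycles are conjugate in $Q(Z)$, and $[w_1,w_2]$ acts as one of them. Since $\Omega_0$ is rich, for every $\gamma$ in the normal closure of $[w_1,w_2]$ and every $x\in X$, some element of $F$ acts as $\gamma$ on $\{x\}\times Z$ and trivially on the rest of $\widehat Z$. Thus $\widehat Z$ is rich, with classes $\{x\}\times Y$, where $Y=\Gamma\backslash Z$.

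\smallskip
\emph{A packing inequality.} Decompose $u$ by Proposition~\ref{p:split}. Fix $x_0\in X$ and write $h_y=h_{(x_0,y)}$ for $y\in Y$. A \emph{placement} is a family $(q_y)$, indexed by a subset of $Y$, of points of $Z$ that lie on one level and in distinct orbits. We claim that every placement satisfies
\begin{equation}\label{e:pack}
\sum_y\lambda_{h_y}(q_y)\le C .
\end{equation}
If $(q_y)$ is a placement then so is $(q_y\gamma)$, for any $\gamma\in F$. By \eqref{e:qi} it therefore suffices to bound $\sum_y|\nabla_sh_y(x,q_y)|$ for fixed $x$ and $s$. By splitting the placement in two, we may assume that it omits at least two indices.

Choose $g\in Q(\widehat Z)$ with $x_0\cdot g=x$ and with $\chi(g)$ equal to the level of the placement. Multiply $g$ on the left by elements of $E_{\{x_0\}\times Y}$. This does not move the particles of the other classes. We may complete the placement, with the appropriate parity, so that the particles $(x_0,y)$ can be brought to the points $(x,n_yq_y)$ for every $(n_y)\in N^Y$ with $\prod n_y$ in a certain coset of $\Lambda$. As $|\nabla_su|\le1$, the sum $\sum_y\nabla_sh_y(x,n_yq_y)$ oscillates by at most $2$ on this set.

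Put $\omega_y=\osc_{n\in N}\nabla_sh_y(x,nq_y)$. The coset condition can be met by changing any single coordinate, so $\sum\omega_y\le2+2\min\omega_y$. Hence $\sum\omega_y\le4$, and the last assertion of Proposition~\ref{p:split} gives \eqref{e:pack}. In particular $\sup\lambda_{h_y}\le C$ for each $y$.

We now show that, if $L$ is large, every placement satisfies
\begin{equation}\label{e:small}
\sum_y\nu_{h_y}(q_y)\le C\eps .
\end{equation}

\emph{Points far from the core.} Let $\eta$ be $\eps$ divided by the largest size of a cell. By compactness there is $R$ with the following property. If $q$ lies in a block or a wire, and $h$ is harmonic over the ball of radius $R$ around $q$, then
\[
\nu_h(q)\le\eps\avg_{\mathrm{cell}(q)}\lambda_h+\eta\max_{|\gamma|\le2R}\lambda_h(q\gamma).
\]
Indeed, a limit of normalized counterexamples would contradict Lemma~\ref{l:amp}.

By the Hahn--Banach theorem, each of the boundedly many linear functionals in the definition of $\nu_h(q)$ splits, on the space of such $h$, into two functionals dominated by the two seminorms on the right. The second is a combination of the differences that define the $\lambda_h(q\gamma)$, with coefficients of total absolute value at most $\eta$. Therefore
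\begin{equation}\label{e:cert}
\nu_h(q)\le\eps\avg_{\mathrm{cell}(q)}\lambda_h+\sum_{|\gamma|\le2R}k_q(\gamma)\lambda_h(q\gamma),\qquad k_q\ge0,\quad\sum_\gamma k_q(\gamma)\le C\eta .
\end{equation}
By periodicity we may take $k_q$ to depend only on the position of $q$ in its cell. Lifting from the tori, we see that \eqref{e:cert} holds in $Z$ at all points at distance more than $R_1$ from the core, for some $R_1$ independent of $L$.

Sum \eqref{e:cert} over the points of a placement that lie at such a distance, treating blocks and wires separately. A cyclic shift of the positions within the cells takes placements to placements. So by \eqref{e:pack} the averages contribute at most $C\eps$. For a fixed position in the cell and a fixed $\gamma$, the points $q_y\gamma$ form a placement. So the remaining terms contribute at most $C\eta$ per position, and at most $C\eps$ in total.

\smallskip
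\emph{Points near the core.} At most $m$ orbits lie within distance $R_1$ of the core, where $m$ does not depend on $L$. Let $q$ belong to one of them, and let $h$ be harmonic on $\widehat Z$ with $\sup\lambda_h\le C$. We claim that for large $L$ one of the following holds:
\begin{itemize}
\item $\nu_h(q)\le\eps/m$;
\item there are $m$ points on the level of $q$, in distinct orbits, at which $\lambda_h\ge\nu_h(q)/(2\eps)$.
\end{itemize}
If not, translate $q$ to level $0$ and let $L\to\infty$. We get a Lipschitz harmonic $h$ on $\widehat{\mathsf J}$ or $\widehat{\mathsf P}$ with $\nu_h(q)\ge\eps/m$. By Proposition~\ref{p:junction}, $\lambda_h>\nu_h(q)/(2\eps)$ at $m$ points of level $0$ with distinct distances from the core. Distance from the core is $\Gamma$-invariant, so for large $L$ these points lie in distinct orbits. This is a contradiction.

A placement has at most $m$ points near the core. Those satisfying the first alternative contribute at most $\eps$. For the others, choose points as in the second alternative greedily, in distinct orbits. By \eqref{e:pack} they contribute at most $2C\eps$. This proves \eqref{e:small}.

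\smallskip
Finally let $n\in S_0$, and identify $Y$ with a set of representatives at level $0$. Then
\[
u(n)-u(1)=\sum_{x\in X}\sum_{y\in Y}\big(h_{(x,y)}(x\cdot n,\,y\,c(x,n))-h_{(x,y)}(x,y)\big).
\]
Each $c(x,n)$ lies in $\ker\chi$, so it is a word of length at most $C$ in $S_0$. The right side is therefore bounded by at most $C$ sums of the form \eqref{e:small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The group $F$ is itself a rich $F$-frame. Starting from it, we apply Propositions~\ref{p:step} and~\ref{p:close} alternately, and construct rich $\Gamma$-frames $\Omega_k$ with groups $Q_k=Q(\Omega_k)$, as follows.

At stage $k$, choose $\eps$ so that the bound in Proposition~\ref{p:step} is at most $1/k$. By compactness there is a radius $r_k\ge k$, larger than the previous radii, with this property: every $1$-Lipschitz function on the ball of radius $r_k$ in $Q_k$ that is harmonic in its interior satisfies $|u(n)-u(1)|\le2/k$ for all $n\in S_0$. Let $\mathcal R_k$ be the set of elements of $F$ of length at most $2r_k+1$ that are trivial in $Q_k$. Apply Proposition~\ref{p:close} to $\Omega_k$ and $\mathcal R_k$, and use the resulting $F$-frame at stage $k+1$. Then $\mathcal R_k$ is trivial in $Q_{k+1}$, so $\mathcal R_k\subseteq\mathcal R_{k+1}$.

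Let $Q$ be the quotient of $F$ by the normal closure of $\bigcup_k\mathcal R_k$. The homomorphism $\chi$ descends to $Q$. Also $Q$ acts on $\Gamma\backslash\Omega_1$, where the $w_j$ are distinct and non-trivial. So $S$ defines a simple $26$-regular Cayley graph of $Q$, on which $\chi$ is harmonic.

Let $u$ be harmonic on $Q$ with $\|\nabla u\|\le1$. For each $k$, it defines a function on the ball of radius $r_k$ in $Q_k$ of the kind considered above. Hence $u(n)=u(1)$ for all $n\in S_0$. Applying this to the translates of $u$ gives $u(gn)=u(g)$ for all $g\in Q$ and $n\in S_0$. Since $S_0$ generates $\ker\chi$, the function $u$ depends only on $\chi$. Being harmonic, it is an affine function of $\chi$.

Suppose that $Q$ has polynomial growth. By Gromov's theorem \cite{Gr} it is virtually nilpotent, and hence finitely presented. Then $Q$ is the quotient of $F$ by the normal closure of a single $\mathcal R_k$, so it maps onto $Q_k$. But $Q_k$ contains a copy of $\Lambda$, and therefore a free abelian group of infinite rank. This is impossible in a finitely generated virtually nilpotent group.
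\end{proof}

\end{document}
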